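\documentclass{article}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Bcal}{\mathcal{B}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Ram}{Ram}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}

\title{Universal definitions of the integers in infinite algebraic extensions of $\Q$}
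\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
For each $m\ge2$ we construct one universal formula that defines the ring of integers in every algebraic extension of $\Q$, finite or infinite, whose degree is not divisible by $m$. No weaker condition on the degree allows such a formula. This extends the theorems of Koenigsmann and Park to the field of constructible numbers, to all towers of nested square roots and, uniformly, to all number fields of odd degree. We also show that an algebraic extension of $\Q$, Galois or not, defines $\Z$ and is undecidable unless its degree is divisible by every positive integer.
\end{abstract}

\section{Introduction}

In 1959, Julia Robinson \cite{Rob59} proved that every number field is undecidable. Her proof has two steps: the ring of integers $\Ocal_K$ is defined in the field $K$, and $\Z$ is defined in $\Ocal_K$. In \cite{Rob62} she turned to extensions of infinite degree. The numbers that now carry her name are a tool for the second step. Vidaux and Videla \cite{VV24} study them for the towers of nested square roots
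$$
K^{\nu,x_0}=\bigcup_{n\ge0}\Q(x_n),\qquad x_{n+1}=\pm\sqrt{\nu+x_n},
$$
and their possible values have since been determined in \cite{JR26}. We have nothing to add about these numbers. Our subject is the decision problem that led to them.

\begin{question}\label{q}
Which algebraic extensions $K$ of $\Q$ are undecidable? When is $\Ocal_K$ definable in $K$, and how simple can the definition be?
\end{question}

We view $[K:\Q]$ as a supernatural number. So an integer $m$ divides $[K:\Q]$ if it divides the degree of some number field contained in $K$. As in \cite{MRS24}, the field $K$ is \emph{big} if every positive integer divides its degree. It is non-big if and only if $\ell^\infty\nmid[K:\Q]$ for some prime $\ell$.

For number fields, Poonen \cite{Po09} gave a uniform $\forall\exists$-definition of $\Ocal_K$. Koenigsmann \cite{Ko16} then proved that $\Z$ is \emph{universally} definable in $\Q$, that is, that $\Q\setminus\Z$ is diophantine. Park \cite{Pa13} and Daans \cite{Da21} extended this to each number field, with a formula that depends on the field. In infinite degree, $\Ocal_K$ was defined in increasingly large classes of fields by Videla \cite{Vi00}, Fukuzaki \cite{Fu12} and Shlapentokh \cite{Sh18}. These definitions use both kinds of quantifiers. In fact, the fields in which $\Ocal_K$ is universally definable form a meager set \cite{EMSW23}.

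For the second step, Mazur, Rubin and Shlapentokh \cite{MRS24} proved that $\Z$ is definable in $\Ocal_K$ whenever $K$ is non-big. They deduced that a non-big field is undecidable when it is the union of a tower of Galois extensions, or of a tower of extensions of bounded degree. This settled Tarski's question on the constructible numbers.

We can now state our main theorem.

\begin{theorem}\label{main}
For every integer $m\ge2$ there is a polynomial $P_m\in\Z[t,x_1,\dots,x_r]$ with the following property. For every algebraic extension $K$ of $\Q$ and every $t\in K$,
$$
\exists\, x\in K^r\quad P_m(t,x)=0
\qquad\Longleftrightarrow\qquad
t\notin\Ocal_K\ \textrm{ or }\ m\mid[K:\Q].
$$
In particular, $\Ocal_K$ is universally definable, without parameters, in every non-big field $K$.
\end{theorem}

Thus the formula $\forall x\ P_2(t,x)\ne0$ defines the integers in all number fields of odd degree at once. The formula $\forall x\ P_3(t,x)\ne0$ defines them in the field of constructible numbers, in the compositum of all quadratic fields, and in every $K^{\nu,x_0}$. The theorem also applies to every $\Z_p$-extension of a number field, and to the compositum of all number fields of degree at most $d$. We know of no earlier universal definition for any of these infinite extensions.

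The condition on the degree is best possible, in the following sense.

\begin{corollary}\label{CorDegrees}
Let $D$ be a set of supernatural numbers, finite or not. There is a universal formula without parameters that defines $\Ocal_K$ in every $K$ with $[K:\Q]\in D$ if and only if some positive integer divides no element of $D$.
\end{corollary}

Taking $t=0$ in Theorem \ref{main} gives a statement that involves no logic.

\begin{corollary}\label{CorVariety}
For every $m\ge2$ there is an affine hypersurface over $\Q$ that has a point over a number field $F$ if and only if $m$ divides $[F:\Q]$.
\end{corollary}

For comparison, Creutz and Viray \cite[Section 7.2]{CV23} found a del Pezzo surface that has a Brauer--Manin obstruction over exactly the fields of odd degree. Our next corollary was obtained for $\Q$ by Koenigsmann.

\begin{corollary}\label{CorAE}
If $K$ is an abelian extension of $\Q$ with finitely many ramified primes, then the $\forall\exists$-theory of the field $K$ is undecidable.
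\end{corollary}

If one alternation of quantifiers is allowed, then only local degrees matter. Given a prime $\ell$, call a finite place $w$ of $K$, above a prime $p$, \emph{$\ell$-finite} if the exponent of $\ell$ in $[F_w:\Q_p]$ is bounded as $F$ runs through the number fields in $K$. Let
$$
R_\ell(K)=\{t\in K\colon w(t)\ge0\textrm{ for every $\ell$-finite place $w$ of $K$}\}.
$$

\begin{theorem}\label{main2}
For every prime $\ell$ there is a $\forall\exists$-formula without parameters that defines $R_\ell(K)$ in every algebraic extension $K$ of $\Q$. If $\ell^\infty\nmid[K:\Q]$, then $R_\ell(K)=\Ocal_K$.
\end{theorem}

Note that $R_\ell(K)=\Ocal_K$ as soon as each finite place of each number field in $K$ has an $\ell$-finite extension. This is the hereditary boundedness condition of \cite{Sh18}. The definitions of $\Ocal_K$ given there also require a uniform bound at \emph{all} the places above $\ell$, which does not follow from $K$ being non-big. Theorem \ref{main2} removes that hypothesis. As a result, we can say exactly when the degree alone forces undecidability.

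\begin{theorem}\label{main3}
For every prime $\ell$ there is a formula without parameters that defines $\Z$ in every algebraic field $K$ with $\ell^\infty\nmid[K:\Q]$. Hence every non-big field is undecidable, and so is each of its subrings. The only supernatural number that is the degree of a decidable algebraic extension of $\Q$ is $\prod_pp^\infty$.
\end{theorem}

Theorem \ref{main3} follows from Theorem \ref{main2}. Indeed, the main theorem of \cite{MRS24} gives one formula without parameters that defines $\Z$ in $\Ocal_K$ for every non-big $K$. We restrict its quantifiers to the definable set $R_\ell(K)=\Ocal_K$. A subring of a non-big field interprets its fraction field, which is again non-big, so it also defines $\Z$. Finally, $\Qbar$ is decidable and has degree $\prod_pp^\infty$.

For example, let $K$ be the fixed field of a Sylow $\ell$-subgroup of $\Gal(\Qbar/\Q)$. This field is so large that all its finite extensions have degree a power of $\ell$. Nevertheless it defines $\Z$, and $P_\ell$ defines $\Ocal_K$ universally in it.

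Central simple algebras have long been used to detect integrality; see \cite{Po09} for quaternion algebras and \cite{Di18,Hu26} for higher degree. The idea of fixing the ramification at one place, so that reciprocity forces it at another, comes from \cite{Ko16,Pa13,Da21}. Two ingredients are added here. First, Proposition \ref{propRam} expresses existentially that a Brauer class ramifies only at the poles of a given element. It holds for classes of any order, whatever the local indices and residue characteristics, and its formula does not depend on the number field. Secondly, we try to write a fixed class over $\Q$ as a sum of two classes with restricted ramification. At an integer $t$, the obstruction to doing so is exactly $[F:\Q]/m\in\Q/\Z$.

In Section \ref{secFacts} we fix notation and recall some facts on Brauer groups. Section \ref{secRam} contains Proposition \ref{propRam}. We prove Theorem \ref{main} and its corollaries in Section \ref{secUniv}, and Theorem \ref{main2} in Section \ref{secLocal}. There we also show that finiteness of all local degrees does not suffice for a universal definition (Proposition \ref{propLocal}).

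Question \ref{q} is not answered here for big fields, such as the maximal solvable extension of $\Q$, and we prove nothing about existential theories. In view of Corollary \ref{CorAE}, we ask:

\begin{question}
Is the $\forall\exists$-theory of every non-big field undecidable? Is this so for the field of constructible numbers?
\end{question}

\section{Notation and some known facts}\label{secFacts}

\begin{notation}
\begin{enumerate}
\item $m\ge2$ is a fixed integer, $k$ is a field of characteristic $0$, $F$ and $L$ are number fields, and $K$ is an algebraic extension of $\Q$.
\item A finite place $v$ of $F$ is identified with its normalized valuation. We write $F_v$ for the completion and $\Ocal_v$ for its valuation ring.
\item For $u\in F$, $\Pol(u)$ is the set of finite places $v$ of $F$ with $v(u)<0$.
\item $\Br(k)$ is the Brauer group, written additively, and $\Br(k)[m]$ is its $m$-torsion. The image of $\beta\in\Br(F)$ over an extension $L$ is $\beta_L$.
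\item For $\beta\in\Br(F)$, $\Ram(\beta)$ is the set of places $v$, finite or not, with $\inv_v\beta\ne0$.
\end{enumerate}
\end{notation}

We will use the following classical facts; see \cite[Sections 14, 20, 28, 31 and 32]{Re75}.

\begin{theorem}\label{thmBrauer}
\begin{enumerate}
\item The local invariants give an exact sequence
$$
0\to\Br(F)\to\bigoplus_v\Br(F_v)\to\Q/\Z\to0,
$$
where the last map is $\sum_v\inv_v$. For $v$ finite, $\inv_v$ is an isomorphism from $\Br(F_v)$ onto $\Q/\Z$. If $w$ is a place of $L$ above $v$, then $\inv_w\beta_L=[L_w:F_v]\inv_v\beta$.
\item $\Br(F)[m]$ is the set of classes of central simple $F$-algebras of degree $m$. A field extension of $F$ of degree $m$ embeds in such an algebra if and only if it splits it.
\item Let $v$ be finite, and let $A$ be a central simple $F_v$-algebra of degree $m$ and index $d$. If $(e_i)$ is an $\Ocal_v$-basis of a maximal order of $A$, then $\det(\Trd(e_ie_j))$ has valuation $m^2(1-1/d)$. Here $\Trd$ is the reduced trace.
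\end{enumerate}
\end{theorem}

A tuple $\gamma=(\gamma_{ijh})_{1\le i,j,h\le m^2}$ of elements of $k$ defines a $k$-algebra $A_\gamma$ with basis $e_1,\dots,e_{m^2}$ and product $e_ie_j=\sum_h\gamma_{ijh}e_h$. The following conditions are existential in the language of rings, by formulas that do not depend on $k$.
\begin{itemize}
\item $A_\gamma$ is central simple. This means that it is associative, that it has an identity, and that the natural linear map $A_\gamma\otimes A_\gamma^{\rm op}\to{\rm End}_k(A_\gamma)$ has non-zero determinant.
\item Two algebras given by structure constants are isomorphic.
\item A given monic polynomial $f$ of degree $m$ is the reduced characteristic polynomial of some $\alpha\in A_\gamma$. This means that left multiplication by $\alpha$ has characteristic polynomial $f^m$. In that case we say that $f$ \emph{occurs} in $A_\gamma$.
\end{itemize}
For $A_\gamma$ central simple, put
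$$
\delta(\gamma)=\det(\Trd(e_ie_j))\ne0.
$$
Since $m\Trd$ is the trace of left multiplication, $\delta$ is a polynomial in $\gamma$ with rational coefficients.

We will often use that an existential formula holds in $K$ if and only if it holds in some number field $F\subseteq K$ that contains its parameters.

\section{Brauer classes that ramify only at poles}\label{secRam}

\begin{lemma}\label{lemSplit}
Let $A$ be a central simple $k$-algebra of degree $m$. If some polynomial that occurs in $A$ has a simple root in $k$, then $A$ is split.
\end{lemma}
\begin{proof}
Let $\lambda\in k$ be a simple root of the reduced characteristic polynomial of $\alpha\in A$. Over an algebraic closure of $k$, the element $\alpha-\lambda$ becomes an $m\times m$ matrix of rank $m-1$. So the right ideal $\{a\in A\colon(\alpha-\lambda)a=0\}$ has dimension $m$ over $k$. Write $A=M_s(D)$, where $D$ is a division algebra of degree $d$. The dimension of any right ideal is a multiple of $sd^2=md$, hence $d=1$.
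\end{proof}

\begin{lemma}\label{lemRoot}
Let $v$ be a finite place of $F$ and let $b,c\in F_v^\times$. If $m\,v(c)<(m-1)v(b)$, then $T^m+cT+b$ has a simple root in $F_v$.
\end{lemma}
\begin{proof}
The substitution $T=-(b/c)U$ turns the polynomial into $b(\kappa U^m-U+1)$, where $\kappa=(-1)^mb^{m-1}/c^m$. By hypothesis $v(\kappa)>0$. So $\kappa U^m-U+1$ reduces to $1-U$, and Hensel's lemma applies.
\end{proof}

\begin{definition}\label{defTheta}
Let $\theta(\gamma,u)$ be the existential formula saying that $A_\gamma$ is central simple, that $u\ne0$, and that there is $b\ne0$ such that all the following polynomials occur in $A_\gamma$:
\begin{enumerate}
\item $T^m+b$ and $T^m-b$;
\item $T^m+bT+b$;
\item $T^m+u^{-1}T+b$;
\item $T^m+bzT+b$, where $z$ runs through the $\gamma_{ijh}$ and $b^{m^2}/\delta(\gamma)$.
\end{enumerate}
For $u\in k^\times$, let $\Bcal_m(k,u)\subseteq\Br(k)$ be the set of classes of the algebras $A_\gamma$ such that $\theta(\gamma,u)$ holds in $k$.
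\end{definition}

\begin{proposition}\label{propRam}
For every number field $F$ and every $u\in F^\times$, we have
$$
\Bcal_m(F,u)=\{\beta\in\Br(F)[m]\colon\Ram(\beta)\subseteq\Pol(u)\}.
$$
\end{proposition}
\begin{proof}
From left to right. Assume that $\theta(\gamma,u)$ holds, with witness $b$. Write $A=A_\gamma$; its class lies in $\Br(F)[m]$. Let $v$ be a place that is not in $\Pol(u)$. We show that $A_v=A\otimes F_v$ is split.

There is nothing to prove if $v$ is complex. If $v$ is real, then one of the two polynomials in item 1 of Definition \ref{defTheta} has a simple real root, and Lemma \ref{lemSplit} applies. So assume that $v$ is finite and $v(u)\ge0$.

\emph{Case 1: $v(b)<0$.} Then $m\,v(b)<(m-1)v(b)$. The polynomial in item 2 has a simple root in $F_v$ by Lemma \ref{lemRoot}, so $A_v$ is split by Lemma \ref{lemSplit}.

\emph{Case 2: $v(b)>0$.} Then $m\,v(u^{-1})\le0<(m-1)v(b)$, and we conclude in the same way with item 3.

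\emph{Case 3: $v(b)=0$.} If $v(z)<0$ for one of the elements $z$ of item 4, then we conclude in the same way with $T^m+bzT+b$. Otherwise all the $\gamma_{ijh}$ lie in $\Ocal_v$, and $v(\delta(\gamma))\le0$. The lattice $\Lambda=\bigoplus_i\Ocal_ve_i$ is then closed under multiplication. So $\Ocal_v+\Lambda$ is an order, and it lies in a maximal order of $A_v$. The discriminant of $\Lambda$ is a multiple of that of the maximal order. If $d$ is the index of $A_v$, then item 3 of Theorem \ref{thmBrauer} gives
$$
m^2(1-1/d)\le v(\delta(\gamma))\le0,
$$
hence $d=1$.

From right to left. Let $\beta\in\Br(F)[m]$ be such that $S=\Ram(\beta)$ is contained in $\Pol(u)$. In particular $S$ consists of finite places. Let $A$ be an algebra of degree $m$ in the class $\beta$. If $S$ is empty, then $A=M_m(F)$. Every monic polynomial of degree $m$ occurs in this algebra, so we may take any basis and $b=1$.

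Assume that $S$ is not empty. The ring $\Ocal_S$ of elements of $F$ that are integral at $S$ is a principal ideal domain. Choose a basis $(e_i)$ of a maximal $\Ocal_S$-order of $A$, and let $\gamma$ be its structure constants. Choose $b\in F$ with $v(b)=1$ for all $v\in S$. For each $v\in S$, the $e_i$ form a basis of a maximal order of $A_v$, so
$$
v(\gamma_{ijh})\ge0,\qquad v(\delta(\gamma))\le m^2,\qquad v(u^{-1})\ge1.
$$
Hence each polynomial $f$ in Definition \ref{defTheta} is Eisenstein at every $v\in S$. So $E=F[T]/(f)$ is a field of degree $m$ over $F$, and its local degree at each $v\in S$ is $m$. By item 1 of Theorem \ref{thmBrauer}, $E$ splits $A$, and by item 2 it embeds in $A$. The image of $T$ has reduced characteristic polynomial $f$. Therefore $\theta(\gamma,u)$ holds.
\end{proof}

\section{Universal definitions}\label{secUniv}

Given distinct primes $p$ and $q$, fix a central simple $\Q$-algebra $C^{p,q}$ of degree $m$ with invariant $1/m$ at $p$, invariant $-1/m$ at $q$, and invariant $0$ elsewhere. Let $\psi_{p,q}(t)$ be the existential formula
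$$
\exists\gamma\,\exists\gamma'\ \Big(\theta(\gamma,t+1/p)\ \wedge\ \theta(\gamma',t+1/q)\ \wedge\ A_\gamma\otimes A_{\gamma'}\cong M_m(C^{p,q}\otimes k)\Big),
$$
where $k$ stands for the ambient field. The structure constants of $C^{p,q}$ are rational numbers, so the formula has no parameters.

Let $\eta\in\Br(F)[m]$ be the class of $C^{p,q}\otimes F$. It ramifies only above $p$ and $q$. Central simple algebras with the same class and the same degree are isomorphic. So by Proposition \ref{propRam}, if $t\in F$ is different from $-1/p$ and $-1/q$, then $\psi_{p,q}(t)$ holds in $F$ if and only if there is $\beta\in\Br(F)[m]$ with
\begin{equation}\label{eqDec}
\Ram(\beta)\subseteq\Pol(t+1/p)\qquad\textrm{and}\qquad\Ram(\eta-\beta)\subseteq\Pol(t+1/q).
\end{equation}

\begin{lemma}\label{lemInt}
If $t\in\Ocal_F$, then $\psi_{p,q}(t)$ holds in $F$ if and only if $m$ divides $[F:\Q]$.
\end{lemma}
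\begin{proof}
Since $t$ is an integer, $\Pol(t+1/p)$ is the set of places above $p$, and $\Pol(t+1/q)$ is the set of places above $q$. So \eqref{eqDec} says that $\beta$ has invariant
$$
\inv_v\eta=[F_v:\Q_p]/m
$$
at each $v$ above $p$, and invariant $0$ at all other places. By Theorem \ref{thmBrauer}, such a class exists if and only if these invariants add up to $0$ in $\Q/\Z$. Their sum is $[F:\Q]/m$.
\end{proof}

\begin{lemma}\label{lemPole}
If $t\in F$ has a pole $w$ that lies above neither $p$ nor $q$, then $\psi_{p,q}(t)$ holds in $F$.
\end{lemma}
\begin{proof}
Write $U=\Pol(t+1/p)$ and $U'=\Pol(t+1/q)$. The place $w$ lies in $U\cap U'$, so $t$ is different from $-1/p$ and $-1/q$.

Every place $v$ above $p$ lies in $U\cup U'$. Indeed, $v\in U$ if $v(t)\ge0$, and $v\in U'$ if $v(t)<0$. By symmetry, the same is true for the places above $q$. So $\Ram(\eta)\subseteq U\cup U'$.

By Theorem \ref{thmBrauer}, there is $\beta\in\Br(F)[m]$ with
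$$
\inv_v\beta=\inv_v\eta\ \textrm{ for }v\in U\setminus\{w\},\qquad
\inv_w\beta=-\sum_{v\in U\setminus\{w\}}\inv_v\eta,
$$
and with invariant $0$ outside $U$. Then $\Ram(\beta)\subseteq U$. The class $\eta-\beta$ can ramify only at $w$ and at places of $\Ram(\eta)\setminus U$, and all of these lie in $U'$. So \eqref{eqDec} holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\psi=\psi_{2,3}\vee\psi_{5,7}$, and let $t\in K$. If $t\notin\Ocal_K$, then $t$ has a pole in $\Q(t)$, and this pole lies above no prime of one of the two pairs. By Lemma \ref{lemPole}, $\psi(t)$ holds in $\Q(t)$, hence in $K$.

If $t\in\Ocal_K$, then $\psi(t)$ holds in $K$ if and only if it holds in some number field $F$ with $t\in F\subseteq K$. By Lemma \ref{lemInt}, this happens if and only if some such $F$ has degree divisible by $m$, that is, if and only if $m\mid[K:\Q]$. So in every $K$ we have
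\begin{equation}\label{eqPsi}
\psi(t)\quad\Longleftrightarrow\quad t\notin\Ocal_K\ \textrm{ or }\ m\mid[K:\Q].
\end{equation}

It remains to replace $\psi$ by a single equation. After clearing denominators and introducing variables for inverses, $\psi(t)$ takes the form $\exists x\,\chi(t,x)$. Here $\chi$ is built from equations with integer coefficients by means of $\wedge$ and $\vee$. Repeatedly replace
$$
f=0\vee g=0\ \textrm{ by }\ fg=0,\qquad\textrm{and}\qquad f=0\wedge g=0\ \textrm{ by }\ f^m-2g^m=0,
$$
until one equation $P_m(t,x)=0$ is left. In any field, a solution of $\chi$ is a zero of $P_m$.

If $m\mid[K:\Q]$, then $P_m(t,\cdot)$ therefore has a zero for every $t\in K$, by \eqref{eqPsi}. If $m\nmid[K:\Q]$, then the irreducible polynomial $X^m-2$ has no root in $K$. So the zeros of $P_m$ in $K$ are exactly the solutions of $\chi$, and again \eqref{eqPsi} gives the result.
\end{proof}

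The necessity in Corollary \ref{CorDegrees} is proved by passing to $\Qbar$, in the spirit of the non-uniformity results of \cite{MRS24}.

\begin{proof}[Proof of Corollary \ref{CorDegrees}]
We may assume that $D$ is not empty. If $m$ divides no element of $D$, then $m\ge2$, and the formula $\forall x\ P_m(t,x)\ne0$ has the required property.

Conversely, assume that every positive integer divides some element of $D$. Suppose that an existential formula $\chi(t)$ defines $K\setminus\Ocal_K$ in every $K$ with degree in $D$. The subset of $\Qbar$ defined by $\chi$ contains $1/2,1/3,1/4,\dots$, so it is cofinite by quantifier elimination. Hence there are an integer $a\in\Z$ and a number field $F$ such that $\chi(a)$ holds in $F$.

Choose $n\in D$ divisible by $[F:\Q]$. A number field has extensions of every finite degree, so $F$ lies in some field $K$ of degree $n$. Then $\chi(a)$ holds in $K$, which is a contradiction.
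\end{proof}

\begin{proof}[Proof of Corollary \ref{CorAE}]
By the Kronecker--Weber theorem, only finitely many primes divide $[K:\Q]$. So $\Ocal_K$ is universally definable in $K$, by Theorem \ref{main}. By work of Kato, Ribet, Rohrlich and Shlapentokh, $\Z$ is existentially definable in $\Ocal_K$; see \cite[Section 5]{MRS26} for this statement. Hence $\Z$ is $\exists\forall$-definable in $K$.

Any parameters in this definition are polynomials over $\Q$ in a single element $\alpha\in K$. Since $K/\Q$ is Galois, each conjugate of $\alpha$ gives another definition of $\Z$. So we can remove the parameters by quantifying existentially over a root of the minimal polynomial of $\alpha$. Hilbert's tenth problem over $\Z$ then reduces to the $\exists\forall$-theory of $K$, and by negation to its $\forall\exists$-theory.
\end{proof}

\section{Fields with bounded local degrees}\label{secLocal}

In this section $m=\ell$ is a prime.

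\begin{lemma}\label{lemKonig}
Let $F\subseteq K$ and let $v$ be a finite place of $F$. If $v$ has no $\ell$-finite extension to $K$, then there is a number field $L$, with $F\subseteq L\subseteq K$, such that $\ell$ divides $[L_w:F_v]$ for every place $w$ of $L$ above $v$.
\end{lemma}
\begin{proof}
Write $K$ as the union of a chain of number fields $F=L_0\subseteq L_1\subseteq\cdots$. Let $X_i$ be the finite set of places of $L_i$ above $v$ whose local degree over $F_v$ is prime to $\ell$. Restriction maps $X_{i+1}$ to $X_i$. If no $X_i$ were empty, then their inverse limit would be non-empty, and it consists of $\ell$-finite places of $K$ above $v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
We claim that $t\in K$ lies outside $R_\ell(K)$ if and only if, for some $p\in\{2,3,5\}$, we have
\begin{equation}\label{eqNotIncl}
t+1/p\ne0\qquad\textrm{and}\qquad\Bcal_\ell(K,t+1/p)\not\subseteq\Bcal_\ell(K,1/p).
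\end{equation}
This proves the first assertion, because \eqref{eqNotIncl} is expressed by the $\exists\forall$-formula
$$
\exists\gamma\ \Big(\theta(\gamma,t+1/p)\ \wedge\ \neg\,\exists\gamma'\big(\theta(\gamma',1/p)\wedge A_\gamma\cong A_{\gamma'}\big)\Big).
$$

Assume first that $t\in R_\ell(K)$ and $t+1/p\ne0$. Any class in $\Bcal_\ell(K,t+1/p)$ comes from some $\beta\in\Bcal_\ell(F,t+1/p)$, with $t\in F\subseteq K$. By Proposition \ref{propRam}, each $v\in\Ram(\beta)$ that is not above $p$ is a pole of $t$. Such a place has no $\ell$-finite extension to $K$.

Let $L\subseteq K$ be the compositum of $F$ and of the fields given by Lemma \ref{lemKonig} for these finitely many places. Then $\beta_L$ ramifies only above $p$, so it lies in $\Bcal_\ell(L,1/p)$ by Proposition \ref{propRam}. Hence \eqref{eqNotIncl} fails.

Assume now that $w(t)<0$ for some $\ell$-finite place $w$ of $K$. Choose a number field $F$, with $t\in F\subseteq K$, so large that $[L_w:F_w]$ is prime to $\ell$ for every number field $L$ between $F$ and $K$. Let $p_1$ and $p_2$ be two primes in $\{2,3,5\}$ that do not lie below $w$, and let $v$ be a place of $F$ above $p_1$. Put $p=p_1$ if $v(t)\ge0$, and $p=p_2$ otherwise. In both cases, $v$ and $w$ are distinct poles of $t+1/p$ in $F$.

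Let $\beta\in\Br(F)$ have invariant $1/\ell$ at $w$, invariant $-1/\ell$ at $v$, and invariant $0$ elsewhere. By Proposition \ref{propRam}, $\beta_K$ lies in $\Bcal_\ell(K,t+1/p)$. If it were in $\Bcal_\ell(K,1/p)$, then $\beta_L$ would be in $\Bcal_\ell(L,1/p)$ for some number field $L$ between $F$ and $K$. This contradicts Proposition \ref{propRam}, since $\beta_L$ ramifies at $w$, and $w$ is not above $p$. So \eqref{eqNotIncl} holds, and the claim is proven.

Finally, assume that $\ell^\infty\nmid[K:\Q]$, and let $t\in K\setminus\Ocal_K$. Choose a number field $F$, with $t\in F\subseteq K$, whose degree is divisible by the largest possible power of $\ell$. Let $v$ be a pole of $t$ in $F$. For every number field $L$ between $F$ and $K$, the sum
$$
\sum_{w\mid v}[L_w:F_v]=[L:F]
$$
is prime to $\ell$, hence so is one of its terms. By Lemma \ref{lemKonig}, $v$ has an $\ell$-finite extension to $K$. So $t\notin R_\ell(K)$, and we conclude that $R_\ell(K)=\Ocal_K$.
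\end{proof}

We finish by showing that the formula of Theorem \ref{main2} cannot be replaced by a universal one. We need the following case of a theorem of Moret-Bailly \cite[Thm. 1.3]{MB89}. The incompleteness hypothesis of that theorem holds here, because no condition is imposed at the archimedean places.

\begin{theorem}\label{thmMB}
Let $S$ be a finite set of primes, and let $X$ be an integral affine scheme of finite type that surjects onto ${\rm Spec}\,\Ocal_F[1/S]$ and has geometrically irreducible generic fibre. For each place $v$ of $F$ above $S$, let $\Omega_v$ be a non-empty open set of smooth points of $X(F_v)$. Then there are a finite extension $F'/F$ in which all these places split completely, and a point of $X(\Ocal_{F'}[1/S])$ whose image under every $F$-embedding $F'\to F_v$ lies in $\Omega_v$.
\end{theorem}

\begin{proposition}\label{propLocal}
There is a Galois extension $K$ of $\Q$, with finite local degree at every prime, in which $\Ocal_K$ is not universally definable, even with parameters.
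\end{proposition}
\begin{proof}
Over a field, every existential formula is equivalent to one of the form $\exists x\,(t,x)\in V$, where $V$ is an affine algebraic set. List the formulas of this form with coefficients in $\Qbar$ as $\chi_1,\chi_2,\dots$, so that each appears infinitely often. Let $S_i$ be the set of the first $i$ primes.

We build Galois number fields $\Q=K_1\subseteq K_2\subseteq\cdots$, and we take $K$ to be their union. Let $M_i$ be the largest algebraic extension of $K_i$ in which all places above $S_i$ split completely; it is Galois over $\Q$. We will always choose $K_{i+1}\subseteq M_i$. Then $K\subseteq M_i$ for every $i$, so the local degrees of $K$ are finite. It is enough to ensure that $\chi_i$ does not define $K\setminus\Ocal_K$ whenever its coefficients lie in $K_i$. If they do not, we put $K_{i+1}=K_i$.

Let $T$ be the infinite set of elements of $\Q\setminus\Z$ that are integral at $S_i$. If $\chi_i(t)$ fails in $M_i$ for some $t\in T$, then it fails in $K$, and we put $K_{i+1}=K_i$.

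Otherwise, choose a point of $V(M_i)$ above each $t\in T$. The Zariski closure of these points has an irreducible component $Z$, over $\Qbar$, on which the coordinate $t$ is not constant. The chosen points that lie on $Z$ are dense in it. So there is a number field $F$, with $K_i\subseteq F\subseteq M_i$, such that $Z$ is defined over $F$ and some chosen point $P$ is a smooth point of $Z(F)$.

The image of $Z(\Qbar)$ under $t$ is cofinite, so $Z$ has a point with $t\in\Z$. After multiplying the coordinates $x$ by a non-zero integer, we may assume that all the coordinates of this point are algebraic integers. The closure $X$ of $Z$ in affine space over $\Ocal_F[1/S_i]$ then surjects onto the base.

For $v$ above $S_i$, let $\Omega_v$ be the set of smooth points of $Z(F_v)$ with $v(t)\ge0$. It is open and it contains $P$. Theorem \ref{thmMB} gives a number field $F'\subseteq M_i$ and a point of $Z(F')$ whose coordinate $t$ is integral both outside $S_i$ and above $S_i$. Let $K_{i+1}$ be the Galois closure of $F'$ over $\Q$. Then $\chi_i$ holds in $K$ at an algebraic integer, so it does not define $K\setminus\Ocal_K$.
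\end{proof}

\begin{remark}
In the field of Proposition \ref{propLocal}, every finite place is $\ell$-finite, so $\Ocal_K$ is $\forall\exists$-definable by Theorem \ref{main2}. By Theorem \ref{main}, this field is big.
\end{remark}

\end{document}
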